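# Asymptotically Optimal Hardness for Independent Sets in Bounded-Degree $k$-Colorable Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge3$ and all large $\Delta$, we prove that no polynomial-time algorithm finds an independent set of size $C_k\,n/(\Delta^{1-2/k}\ln^{1/k}\Delta)$ in $n$-vertex $k$-colorable graphs of maximum degree $\Delta$, unless $\mathbf{NP}\subseteq\mathbf{BPP}$. The semidefinite rounding of Karger, Motwani and Sudan achieves this size up to a constant factor, so it is asymptotically optimal. For $3$-colorable graphs the threshold is $\Theta(n/(\Delta\ln\Delta)^{1/3})$. The previous hardness result of this form required $k\ge7$ and did not match the exponent of $\Delta$. Our reduction starts from Unique Games and uses bounded degree to obtain perfect completeness: after random sparsification, the miscolored edges are spread so thinly that they can be repaired one at a time. On the way, we show that Unique Games remains hard when the violated constraints are promised to have small operator norm.

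## 1 Introduction

Given an $n$-vertex graph that is promised to be $k$-colorable, how large an independent set can be found in polynomial time? One of size $n/k$ exists, and finding a large one is the basic step of approximate coloring algorithms. We study graphs of maximum degree $\Delta$, where $\Delta$ is a large constant.

The greedy algorithm finds $n/(\Delta+1)$ vertices. Karger, Motwani and Sudan [KMS98] obtained $\Omega(n/(\Delta^{1-2/k}\sqrt{\ln\Delta}))$ by semidefinite programming. Halperin, Nathaniel and Zwick [HNZ02] sharpened the analysis to $\Omega(n/F_k(\Delta))$, where
$$F_k(\Delta)=\Delta^{1-2/k}(\ln\Delta)^{1/k}.$$
Feige, Langberg and Schechtman [FLS04] showed that the vector coloring relaxation cannot beat the exponent $1-2/k$, which leaves other algorithms open.

On the hardness side, Guruswami and Sinop [GS11] obtained the exponent $1-c/(k-1)$, with an absolute constant $c\le4$, for $k\ge7$. They assumed the 2-to-1 Conjecture, which has since been proved [OAI26b]. For $k=3$, even the hardness of finding a linear-size independent set is recent [OAI26c], and that theorem states no rate in $\Delta$. We close the gap for every $k$.

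> **Theorem 1.1.** For every $k\ge3$ there is a constant $C_k$ such that the following holds for all sufficiently large $\Delta$. Unless $\mathbf{NP}\subseteq\mathbf{BPP}$, no polynomial-time algorithm finds an independent set of size at least $C_k\,n/F_k(\Delta)$ in every $n$-vertex $k$-colorable graph of maximum degree at most $\Delta$.

Thus the approximation threshold of Independent Set on these graphs is $\Theta(F_k(\Delta))$. It also follows that coloring them with $F_k(\Delta)/C_k$ colors is hard. Table 1 compares the bounds.

| Result | Size of the independent set | Range | Source |
|---|---|---|---|
| Algorithm | $\Omega(n/F_k(\Delta))$ | $k\ge3$ | [KMS98, HNZ02] |
| Hardness | $O(n/\Delta^{1-c/(k-1)})$ | $k\ge7$ | [GS11, OAI26b] |
| Hardness | $\delta n$ for every fixed $\delta>0$ | $k\ge3$ | [OAI26c] |
| Hardness | $O(n/F_k(\Delta))$ | $k\ge3$ | Theorem 1.1 |

*Table 1: Finding independent sets in $k$-colorable graphs.*

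### 1.1 From Unique Games to $k$-Colorable Graphs

Our reduction shares its use of subsampling with the work of Lee, Svensson and Thiery [LST25] on $k$-Set Packing. They subsample a hard instance until its degree is tied to the other parameters. The bounded degree then permits an exact gadget where dense instances permit only a lossy one. Bounded degree plays a similar role in our completeness proof, with a circle of colors in place of their gadget of affine lines. On a dense instance the circle gives only an approximate coloring. After subsampling, it gives an exact one.

Our source of hardness is Khot's Unique Games Conjecture [Kho02], proved in the recent preprint [OAI26a]. This is the only recent result we use. Without it, our proof gives Theorem 1.1 conditionally on the conjecture.

**Further References:** Dinur, Mossel and Regev [DMR09] derived hardness for *almost* $3$-colorable graphs from Unique Games. Hardness for exactly $3$-colorable graphs was derived from conjectures with perfect completeness in [DMR09, GS20, BKLM21]. Subsampling to bounded degree is used in [Tre01, AKS11, GS11, LM24], and blowing up an instance and subsampling it to obtain large girth is used in [EHK98]. When $\Delta$ is a large enough power of $n$, the exponent $1/3$ can be beaten [ACC06].

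### 1.2 Technical Overview

**Dinur, Mossel and Regev.** The standard reduction replaces each variable by a cube $[k]^R$, and adjacent points differ in every matched coordinate. Sets without influential coordinates then behave like Gaussian sets at correlation $-1/(k-1)$, exactly as in the rounding of [KMS98]. The difficulty is completeness, because violated constraints create monochromatic edges. There are two obstacles to repairing them. First, the intended coloring is rigid, since every vertex sees all the other colors. Second, the violated constraints may fill a small region that is as hard as a NO instance.

**Bounded degree makes the gadget exact.** We replace the $k$ colors by a circle of length $kQ$, cut into $k$ arcs. Edges join points at distance at least $Q+1$, one more than a proper coloring needs. Choosing this surplus at many scales keeps the least eigenvalue close to $-1/(k-1)$.

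The spare unit lets us rotate one endpoint of a bad edge and let the rotation fade out over a ball of radius $Q$. Gradual rotations of this kind appear in precoloring extension [AW06]. In the dense graph these balls collide. After subsampling, they can be chosen disjoint, provided that the bad edges had small operator norm.

**Obtaining small operator norm.** We run $t$ copies of the game and let each tuple follow its first copy that is far from the violated constraints. Occasionally resampling a copy, in the spirit of [RST12], makes the set of tuples with no such copy expand.

Switching between copies creates new violations along a boundary. We therefore attach to each copy a height that determines where this boundary lies, and let the height jump at $M$ different scales. The steps that cross the boundary then form a Hilbert-type matrix of norm $O(1/M)$.

**Matching the logarithm.** A plain union bound over vertex sets would lose a factor $(\ln\Delta)^{1/k}$. We avoid this loss by bounding the edge weight inside a set in terms of the entropy of its density profile.

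## 2 Preliminaries

Fix $k\ge3$, and put $\rho=\frac1{k-1}$, $q=\frac1{k-2}$ and $p=2+2q=\frac2{1-\rho}$. On $[0,1]$ define
$$\varphi(x)=x\ln(e/x),\qquad \Psi(x)=x^p\ln^q(e/x),$$
both equal to $0$ at $0$. The function $\varphi$ is concave and $x\le\varphi(x)\le1$. The function $\Psi$ is convex, increasing and $3$-Lipschitz, with $\Psi(1)=1$. Indeed, $\Psi'(0)=0$ and $\Psi'(1)=2+q$, and with $\ell=\ln(e/x)\ge1$,
$$\Psi''(x)=x^{p-2}\ell^{q-2}\big(p(p-1)\ell^2-q(2p-1)\ell+q(q-1)\big)>0 .$$

**Definition 2.1 (Kernels).** A *kernel* on a finite set $X$ is a nonnegative $X\times X$ matrix. A *walk* is a symmetric kernel with row sums $1$, and $J$ is the walk with all entries equal. We write $\|\cdot\|$ for the operator norm and $\langle f,g\rangle=\mathbb E_{x\in X}f(x)g(x)$. The kernel $K[A,B]$ is $K$ with all entries outside $A\times B$ set to zero.

Walks have norm $1$, and $\|J[A,B]\|=\sqrt{|A||B|}/|X|$. The norm of a kernel is monotone in its entries and multiplicative under tensor products. We also use *Schur's test*: if a positive vector $w$ satisfies $Kw\le aw$ and $K^{\mathsf T}w\le bw$, then $\|K\|\le\sqrt{ab}$.

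**Definition 2.2 (Unique game).** A unique game $\Pi$ consists of:

- a set $U$ of *centers*, a set $V$ of *vertices*, and an alphabet $[R]$;
- a distribution on constraints $(u,v,\pi)$, where $\pi$ is a permutation of $[R]$ and $v$ is uniform in $V$.

Its value $\mathrm{val}(\Pi)$ is the maximum of $\Pr[\alpha(u)=\pi(\beta(v))]$ over labelings $\alpha:U\to[R]$ and $\beta:V\to[R]$.

Uniformity of $v$ is no restriction. Given a list of constraints, replace each vertex by as many copies as its degree, and send each constraint to a random copy. This preserves the value.

**Theorem 2.3 ([OAI26a]).** For all $\varepsilon_0,\delta_0\in(0,1/2)$ there is $R$ such that it is NP-hard to distinguish unique games over $[R]$ of value at least $1-\varepsilon_0$ from those of value at most $\delta_0$.

**Definition 2.4 (Steps).** A *step* of $\Pi$ draws a center $u$ and then, independently given $u$, two constraints $(u,v,\pi)$ and $(u,v',\pi')$. It *violates* $\beta$ if $\pi(\beta(v))\ne\pi'(\beta(v'))$. The *step walk* and the *violation kernel* are
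$$P(v,v')=\Pr[v'\mid v],\qquad D_\beta(v,v')=\Pr[v'\text{ and }\beta\text{ is violated}\mid v].$$

Both are symmetric. If $\mathrm{val}(\Pi)\ge1-\varepsilon_0$, then some $D_\beta$ has average row sum at most $2\varepsilon_0$.

**Definition 2.5 (Phases).** A *phase function* on $X$ is a map $\psi:X\to\mathbb Z_{kQ}$. A pair of points is *wide* if their phases are at circular distance at least $Q+1$, and *narrow* otherwise. For a walk $H$, the kernel $H_\psi$ keeps only the entries at narrow pairs.

If the ends of every edge of a graph have phases at distance at least $Q$, then $\lfloor\psi/Q\rfloor$ is a proper $k$-coloring.

## 3 From Unique Games to Spectral Unique Games

In this section we replace the bound on the average row sum of $D_\beta$ by a bound on its norm.

**Theorem 3.1.** For all $\eta,\delta\in(0,1)$ there is an alphabet size for which it is NP-hard to distinguish the following cases for a unique game $\Pi^*$.

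- (Completeness) Some labeling $\beta$ has $\|D_\beta\|\le\eta$.
- (Soundness) $\mathrm{val}(\Pi^*)\le\delta$.

*Proof.* We may assume that $\eta$ and $\delta$ are rational. Let $\gamma=\min(\eta,\delta)/4$, and choose $t$ with $(1-\gamma/2)^t\le\eta/4$. Then choose an integer $M$ and $\theta\in(0,\eta/4]$ with $2t(3\sqrt\theta+16/M)\le\eta/4$, and let $N=2^M$. Take a game $\Pi$ from Theorem 2.3 with
$$\varepsilon_0=\frac{\theta^2}{2(1+1/\theta)^N},\qquad\delta_0=\frac\delta{2t},$$
and let $P$ be its step walk.

**Adding heights.** We define a game $\Pi_1$ with vertex set $V_1=V\times\{0,\dots,N-1\}$. With probability $\gamma$, its constraint consists of a special center $\bot$, a uniform vertex and the identity permutation. Otherwise, independently draw $(u,v,\pi)$ from $\Pi$, a uniform height $\xi$ and a uniform scale $i\in[M]$. The center is then $(u,i,\lfloor\xi/2^i\rfloor)$, the vertex is $(v,\xi)$, and the permutation is $\pi$.

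The step walk of $\Pi_1$ is
$$S=(1-\gamma)\,P\otimes\Lambda+\gamma J,$$
where $\Lambda$ resamples the lowest $i$ bits of $\xi$ for a random $i\in[M]$. Scale $i$ can lead from $\xi$ to $\xi'$ only if $2^i\ge1+|\xi-\xi'|$, and then does so with probability at most $2^{-i}$. Hence
$$\Lambda(\xi,\xi')\le\frac2{M(1+|\xi-\xi'|)}.\tag{1}$$

**Claim 3.2.** If $\mathrm{val}(\Pi)\ge1-\varepsilon_0$, then there are a labeling $\beta_1$ of $V_1$ and a set $A\subseteq V_1$, with complement $\bar A$, such that
$$\|D_{\beta_1}[A,A]\|\le\gamma+\theta,\qquad\|S[\bar A,\bar A]\|\le1-\gamma/2,\qquad\|S[A,\bar A]\|\le3\sqrt\theta+16/M.$$

*Proof.* Take $\beta_0$ such that $D_{\beta_0}$ has average row sum at most $2\varepsilon_0$, and let $\beta_1(v,\xi)=\beta_0(v)$. Let $B_0$ be the set of vertices whose row sum exceeds $\theta$, and let
$$B_{j+1}=B_j\cup\Big\{v:\sum_{v'\in B_j}P(v,v')>\theta\Big\}.$$
Markov's inequality gives $|B_0|\le2\varepsilon_0|V|/\theta$ and $|B_{j+1}|\le(1+1/\theta)|B_j|$. Therefore $|B_{N-1}|\le\theta|V|$.

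Let $\ell(v)$ be the least $j<N$ with $v\in B_j$, and let $\ell(v)=N$ if there is none. Define
$$A=\{(v,\xi):\xi<\ell(v)\}.$$
Then $A$ contains no vertex over $B_0$, and $\bar A$ has density at most $\theta$.

The first bound follows from $D_{\beta_1}[A,A]\le\gamma J+D_{\beta_0}[\bar B_0,\bar B_0]\otimes\Lambda$ and Schur's test. For the second, $\|S[\bar A,\bar A]\|\le1-\gamma+\gamma\theta\le1-\gamma/2$.

For the third bound, write $P=P_0+E+E^{\mathsf T}$, where $P_0$ keeps the entries with $|\ell(v)-\ell(v')|\le1$ and $E$ keeps those with $\ell(v')\le\ell(v)-2$. A vertex with $\ell(v)=j\ge2$ is outside $B_{j-1}$, so it sends mass at most $\theta$ into $B_{j-2}$. Thus $E$ has row sums at most $\theta$ and column sums at most $1$, and $\|E\|\le\sqrt\theta$. Also $\|J[A,\bar A]\|\le\sqrt\theta$.

It remains to bound $Y=(P_0\otimes\Lambda)[A,\bar A]$. Define a positive integer *depth* by $a(v,\xi)=\ell(v)-\xi$ on $A$ and $a(v,\xi)=\xi-\ell(v)+1$ on $\bar A$. Consider a nonzero entry of $Y$ whose ends have depths $a$ and $a'$. Then $a+a'\le|\xi-\xi'|+2$, so (1) bounds this entry by $4P(v,v')/(M(a+a'))$. For a fixed $v'$, each depth occurs at most once on each side of the partition. Moreover,
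$$\sum_{a'\ge1}\frac1{(a+a')\sqrt{a'}}\le\sum_{a'\le a}\frac1{a\sqrt{a'}}+\sum_{a'>a}(a')^{-3/2}\le\frac4{\sqrt a}.$$
As in the classical proof of Hilbert's inequality, Schur's test with $w=a^{-1/2}$ now gives $\|Y\|\le16/M$. ∎

**Final construction.** The game $\Pi^*$ draws $t$ independent constraints of $\Pi_1$. Its center and vertex are the resulting $t$-tuples. Its alphabet is $[t]\times[R]$, and its permutation maps $(j,a)$ to $(j,\pi_j(a))$. It has polynomial size, and its step walk is $S^{\otimes t}$.

**Completeness.** Call a coordinate *safe* if it lies in $A$. Let $\beta(x_1,\dots,x_t)=(j,\beta_1(x_j))$, where $j$ is the first safe coordinate, and label the tuple arbitrarily if there is none. Every step that violates $\beta$ is of one of three types.

1. Some coordinate moves between $A$ and $\bar A$. These steps have norm at most $2t\|S[A,\bar A]\|\le\eta/4$.
2. Neither end has a safe coordinate. These steps have norm at most $\|S[\bar A,\bar A]\|^t\le\eta/4$.
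3. Both ends have the same first safe coordinate $j$, and $\beta_1$ is violated there. These steps form the kernel
$$\sum_{j=1}^tS[\bar A,\bar A]^{\otimes(j-1)}\otimes D_{\beta_1}[A,A]\otimes S^{\otimes(t-j)}.$$
The summands occupy disjoint diagonal blocks, so the norm is at most $\gamma+\theta\le\eta/2$.

Hence $\|D_\beta\|\le\eta$.

**Soundness.** Suppose that $\mathrm{val}(\Pi)\le\delta_0$, and fix labelings of $\Pi^*$. Given the vertex, each coordinate has center $\bot$ with probability $\gamma$. So the coordinate named by the label of the vertex has center $\bot$ with probability $\gamma$.

Now fix $j$. Condition on all other coordinates, on the $j$-th center not being $\bot$, and on the $j$-th height and scale. The two labelings become labelings of $\Pi$. The probability that both name coordinate $j$ and satisfy the constraint is therefore at most $\delta_0$. Thus $\mathrm{val}(\Pi^*)\le\gamma+t\delta_0\le\delta$. ∎

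## 4 Reduction from Spectral Unique Games to Weighted Graphs

This section contains the gadget. Note that the circle is fixed before $\eta$ is chosen.

**Theorem 4.1.** There is $c=c(k)\in(0,1]$ with the following property. For every $\varepsilon\in(0,1)$ there is $Q$ such that, for every $\eta\in(0,1)$, it is NP-hard to distinguish the following cases for a walk $H$ on a set $X$.

- (Completeness) Some $\psi:X\to\mathbb Z_{kQ}$ has $\|H_\psi\|\le\eta$.
- (Soundness) Every $f:X\to[0,1]$ satisfies
$$\langle f,Hf\rangle\ge c\,\Psi(\mathbb E\,\varphi(f))-\varepsilon.\tag{2}$$

*Proof.* Let $\varepsilon_1=\varepsilon/10$, $m=\lceil16/\varepsilon_1\rceil$, $Q=2^{m+2}$ and $\Omega=\mathbb Z_{kQ}$.

**The gadget.** Draw $j\in[k-1]$ and $i\in[m]$ uniformly, and then $r\in[2^i]$ uniformly. Let $s=jQ+r$ if $j\le k/2$, and $s=jQ-r$ otherwise. The walk $T$ on $\Omega$ adds $s$ or $-s$ with equal probability. Since $1\le r\le Q/4$ and $k\ge3$, we have $Q+1\le s\le(k-1)Q-1$. So $T$ always moves by circular distance at least $Q+1$.

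The next two claims are proved in Appendix B. The second one defines $c$.

**Claim 4.2.** On functions orthogonal to the constants, all eigenvalues of $T$ lie in $[-\rho-8/m,\,1)$.

**Claim 4.3.** There is $c=c(k)\in(0,1]$ with the following property. Let $\rho\le\rho'\le0.6$, and let $W,W'$ be standard Gaussian vectors whose coordinate pairs are independent and have correlation $-\rho'$. Then every measurable $G$ with values in $[0,1]$ satisfies
$$\mathbb E\,G(W)G(W')\ge c\,\Psi\big(\mathbb E\,\varphi(G(W))\big)-(\rho'-\rho).$$

Fix a real orthonormal eigenbasis $e_0=1,e_1,\dots$ of $T$, with eigenvalues $\lambda_j$. Expand $g:\Omega^R\to[0,1]$ as $g(x)=\sum_\sigma\hat g(\sigma)\prod_ae_{\sigma_a}(x_a)$. Let $|\sigma|$ count the nonzero entries of $\sigma$, and put
$$\mathrm{Inf}_a^{\le K}(g)=\sum_{\sigma_a\ne0,\ |\sigma|\le K}\hat g(\sigma)^2.$$
Each influence is convex in $g$ and at most $1$, and their sum is at most $K$.

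**Claim 4.4.** There are $\tau>0$ and $K$, independent of $R$, such that every $g:\Omega^R\to[0,1]$ with $\max_a\mathrm{Inf}_a^{\le K}(g)\le\tau$ satisfies
$$\langle g,T^{\otimes R}g\rangle\ge c\,\Psi(\mathbb E\,\varphi(g))-6\varepsilon_1.$$

*Proof.* Let $\rho'=\rho+\varepsilon_1$. By Claim 4.2 there is $\kappa\in(0,1)$ such that $\lambda_j/\kappa^2\in[-\rho',1]$ for all $j\ge1$. For independent standard Gaussians $Y_{a,j}$, define
$$\tilde g(x)=\sum_\sigma\kappa^{|\sigma|}\hat g(\sigma)\prod_ae_{\sigma_a}(x_a),\qquad g^*(Y)=\sum_\sigma\kappa^{|\sigma|}\hat g(\sigma)\prod_{a:\sigma_a\ne0}Y_{a,\sigma_a}.$$
The function $\tilde g$ averages $g$ after resampling each coordinate with probability $1-\kappa$. So it takes values in $[0,1]$, and $\mathbb E\,\varphi(\tilde g)\ge\mathbb E\,\varphi(g)$.

Let $[y]$ be the point of $[0,1]$ nearest to $y$, and let $G=[g^*]$. Apply the invariance principle (Theorem C.1) to the uniformly continuous functions $y^2-(y-[y])^2$ and $\varphi([y])$. Since $\mathbb E(g^*)^2=\mathbb E\,\tilde g^2$, suitable $\tau$ and $K$ give
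$$\|g^*-G\|_2\le\varepsilon_1,\qquad\mathbb E\,\varphi(G)\ge\mathbb E\,\varphi(g)-\varepsilon_1.$$

For each $j\ge1$ choose $b_j\in[0,1]$ with $\lambda_j/\kappa^2=b_j-(1-b_j)\rho'$. Take $W,W'$ as in Claim 4.3 and an independent standard Gaussian vector $Z$. Set
$$Y_{a,j}=\sqrt{b_j}\,Z_{a,j}+\sqrt{1-b_j}\,W_{a,j},\qquad Y'_{a,j}=\sqrt{b_j}\,Z_{a,j}+\sqrt{1-b_j}\,W'_{a,j}.$$
These two variables have correlation $\lambda_j/\kappa^2$. Therefore
$$\langle g,T^{\otimes R}g\rangle=\mathbb E\,g^*(Y)g^*(Y')\ge\mathbb E\,G(Y)G(Y')-2\varepsilon_1.$$
Apply Claim 4.3 for each fixed $Z$, and then average over $Z$ using the convexity of $\Psi$. This gives $\mathbb E\,G(Y)G(Y')\ge c\Psi(\mathbb E\,\varphi(G))-\varepsilon_1$. The claim follows because $\Psi$ is increasing and $3$-Lipschitz. ∎

**Final construction.** Take a game from Theorem 3.1 with parameters $\eta$ and $\delta=\varepsilon_1\tau^2/(4K)$. Call its vertex set $V$ and its alphabet $[R]$, and let $X=V\times\Omega^R$.

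Draw a step $(u,v,\pi),(u,v',\pi')$ of the game. Independently draw a uniform $x\in\Omega^R$, and move from $x$ to $y$ by $T^{\otimes R}$. Output the pair
$$(v,x\circ\pi),\quad(v',y\circ\pi'),\qquad\text{where }(x\circ\pi)_a=x_{\pi(a)}.$$
This distribution is symmetric and has uniform marginals. Let $H$ be its transition matrix, which can be computed in polynomial time. For a function $f$ on $X$, write $f_v=f(v,\cdot)$.

**Completeness.** Suppose that $\|D_\beta\|\le\eta$, and set $\psi(v,z)=z_{\beta(v)}$. If the step does not violate $\beta$, then the two phases are the same coordinate of $x$ and of $y$, so the pair is wide. For nonnegative $f$ and $f'$, Cauchy–Schwarz over $(x,y)$ therefore gives
$$\langle f,H_\psi f'\rangle\le\mathbb E\big[\mathbf 1_{\beta\text{ violated}}\,\|f_v\|_2\,\|f'_{v'}\|_2\big]\le\eta\|f\|_2\|f'\|_2.$$
Thus $\|H_\psi\|\le\eta$.

**Soundness.** Suppose that the game has value at most $\delta$, and fix $f:X\to[0,1]$. Let $g_u(x)=\mathbb E[f_v(x\circ\pi)\mid u]$, so that
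$$\langle f,Hf\rangle=\mathbb E_u\langle g_u,T^{\otimes R}g_u\rangle.$$

We use the standard decoding of [KKMO07]. Call $u$ *influential* if $\mathrm{Inf}_a^{\le K}(g_u)>\tau$ for some $a$, and label it by such an $a$. By convexity, $\mathrm{Inf}^{\le K}_{\pi^{-1}(a)}(f_v)\ge\tau/2$ with probability at least $\tau/2$ given $u$. Each $f_v$ has at most $2K/\tau$ coordinates with that much influence, and we label $v$ by a random one of them, if any exist. Hence
$$\delta\ge\Pr[u\text{ is influential}]\cdot\frac{\tau^2}{4K},$$
so a center is influential with probability at most $\varepsilon_1$.

Claim 4.4 applies to all other centers. Using $0\le c\Psi\le1$, the convexity of $\Psi$ and the concavity of $\varphi$, we get
$$\langle f,Hf\rangle\ge c\,\mathbb E_u\Psi(\mathbb E\,\varphi(g_u))-7\varepsilon_1\ge c\,\Psi(\mathbb E\,\varphi(f))-\varepsilon.\qquad∎$$

## 5 From Weighted Graphs to Bounded-Degree Graphs

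We now subsample $H$. This both bounds the degree and makes the completeness perfect.

**Theorem 5.1.** For every $c\in(0,1]$ there is $C=C(k,c)$ with the following property. For all sufficiently large $\Delta$ there is $\varepsilon\in(0,1)$, and for every $Q$ there is $\eta\in(0,1)$, such that a randomized polynomial-time algorithm turns any walk $H$ on a set $X$ into a graph $G$ of maximum degree at most $\Delta$. With probability at least $0.9$:

- (Completeness) If $\|H_\psi\|\le\eta$ for some $\psi:X\to\mathbb Z_{kQ}$, then $G$ is $k$-colorable.
- (Soundness) If (2) holds for every $f$, then all independent sets of $G$ have size less than $C|V(G)|/F_k(\Delta)$.

*Proof.* Let $d=\Delta/100$. Define $C_0$ by $c(C_0^k/4)^q=8$, and put $\mu=C_0/F_k(d)$. For large $\Delta$ we have $\mu<1$ and $\ln(e/\mu)\ge\frac14\ln d$. Since $\Psi(x)/x=(x^k\ln(e/x))^q$ is increasing,
$$c\,d\,\Psi(h)\ge8h\qquad\text{for all }h\in[\mu,1].\tag{3}$$

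Set $\varepsilon=\mu/d$, $L=2Q$ and $\eta=d^{-9(L+1)}/(L+1)$. Let $b=\max(|X|,b_0)$ for a sufficiently large constant $b_0$. Terms $o(\cdot)$ below refer to $b\to\infty$. Finally, let
$$n=b|X|,\qquad g=\lfloor\log_d\sqrt b\rfloor,\qquad s=\lfloor g/(L+1)\rfloor\ge1.$$

The graph is built in two stages.

- Let $G_1$ have vertex set $X\times[b]$. Join distinct vertices $(x,i)$ and $(x',i')$ independently with probability $d\,H(x,x')/b$.
- Delete every vertex that has degree above $\Delta$ in $G_1$ or lies on a cycle of $G_1$ of length at most $g$. Call the result $G$.

In the completeness case, give $(x,i)$ the phase $\psi(x)$. A *chain* is a path with exactly $s$ narrow edges, which begins and ends with a narrow edge and has at most $L$ wide edges between consecutive narrow edges. The following two claims are proved in Appendix B.

**Claim 5.2.** With probability at least $0.97$, the graph $G$ has at least $n/2$ vertices.

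**Claim 5.3.** If $\|H_\psi\|\le\eta$, then with probability at least $0.99$ the graph $G_1$ contains no chain.

**Completeness.** Suppose that there is no chain. Let $\mathrm{dist}_0$ be the distance in the subgraph of $G$ formed by the wide edges.

*Ordering the narrow edges.* We first show that every nonempty set $\mathcal F$ of narrow edges of $G$ contains an edge $e$ with an end $v$ such that all ends of all other edges of $\mathcal F$ are at $\mathrm{dist}_0$ more than $2Q$ from $v$.

Suppose not, and traverse any edge of $\mathcal F$. From the end just reached, follow a shortest wide path, of length at most $2Q$, to an end of a different edge of $\mathcal F$. Traverse that edge and repeat, stopping after $s$ narrow edges. The resulting route never uses the same edge twice in a row, and it has at most $s(L+1)\le g$ edges. Since $G$ has no cycle of length at most $g$, the route is a path. It is therefore a chain, a contradiction.

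Remove such edges one at a time, starting from the set of all narrow edges, and list them in reverse order. This gives an ordering $u_1v_1,u_2v_2,\dots$ of the narrow edges such that
$$\mathrm{dist}_0(v_i,u_j)>2Q\quad\text{and}\quad\mathrm{dist}_0(v_i,v_j)>2Q\qquad\text{for all }j<i.\tag{4}$$
Moreover $\mathrm{dist}_0(v_i,u_i)>Q$, since $G$ has no cycle of length at most $Q+1$.

*Repairing them.* For $i=1,2,\dots$, choose an integer $z_i$ with $|z_i|\le Q$ such that adding $z_i$ to the phase of $v_i$ puts it at distance at least $Q$ from the current phase of $u_i$. This is possible because the circle has length at least $3Q$. Then add
$$\operatorname{sign}(z_i)\cdot\max\{|z_i|-\mathrm{dist}_0(v_i,w),\,0\}$$
to the phase of every vertex $w$.

Round $i$ does not change the phase of $u_i$, and by (4) it does not change the ends of any earlier edge. So all narrow edges finish with phases at distance at least $Q$.

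Now consider a wide edge. Each round changes the difference of its phases by at most $1$. Round $i$ can affect it only if both its ends lie in the $\mathrm{dist}_0$-ball of radius $Q$ around $v_i$. These balls are disjoint by (4), so at most one round affects the edge. Its phases also finish at distance at least $Q$. Hence $G$ is $k$-colorable.

**Soundness.** The *profile* of a set $I\subseteq X\times[b]$ is $f(x)=|I\cap(\{x\}\times[b])|/b$. Fix a profile with $\mathbb Ef\ge\mu$, and let $h=\mathbb E\,\varphi(f)\in[\mu,1]$. The number of sets with this profile is
$$\prod_{x\in X}\binom b{bf(x)}\le\exp\Big(b\sum_x\varphi(f(x))\Big)=e^{nh}.$$
For each such set, the edge probabilities of the pairs inside it sum to at least
$$\frac{dn}2\Big(\langle f,Hf\rangle-\frac1b\Big)\ge\frac{dn}2\Big(c\Psi(h)-\varepsilon-\frac1b\Big)\ge n(4h-\mu)\ge3nh.$$
Here we used (2), (3) and $b\ge d/\mu$. So the set is independent in $G_1$ with probability at most $e^{-3nh}$.

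There are $(b+1)^{|X|}=e^{o(n)}$ profiles. By a union bound, $G_1$ has an independent set of size at least $\mu n$ with probability at most $e^{o(n)-2\mu n}\le0.01$.

Since $G$ is an induced subgraph of $G_1$, Claim 5.2 shows that, with probability at least $0.96$, its independent sets have size less than $2\mu|V(G)|$. For large $\Delta$ we have $2\mu\le400C_0/F_k(\Delta)$, so we may take $C=400C_0$. ∎

### 5.1 Conclusion and Open Questions

We determined, up to a factor depending only on $k$, the size of the independent sets that can be found efficiently in $k$-colorable graphs of bounded degree. The hard instances even have girth $\Omega(\log n/\log\Delta)$.

For coloring the whole graph, our result is only a lower bound. The algorithm of [HNZ02] uses $O(F_k(\Delta)\log n)$ colors, and we do not know whether the factor $\log n$ can be removed for constant $\Delta$. It would also be interesting to find the leading constant in Theorem 1.1, and to make the reduction deterministic.

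## A Proof of Theorem 1.1

Take $c$ from Theorem 4.1, and let $C_k=C(k,c)$ be given by Theorem 5.1. For a large $\Delta$, choose the remaining constants in this order: $\varepsilon$ from Theorem 5.1, then $Q$ from Theorem 4.1, then $\eta$ from Theorem 5.1.

Suppose that an algorithm as in Theorem 1.1 exists. Given an instance $H$ of the NP-hard problem of Theorem 4.1, construct $G$ by Theorem 5.1 and run the algorithm on $G$ for its polynomial time bound. Accept if it returns an independent set of size at least $C_k|V(G)|/F_k(\Delta)$.

In the completeness case, $G$ is $k$-colorable with probability at least $0.9$, and then we accept. In the soundness case, with probability at least $0.9$ no such set exists, and then we reject. Hence $\mathbf{NP}\subseteq\mathbf{BPP}$. ∎

## B Proof of Claims

*Proof of Claim 4.2.* The nontrivial eigenvalues of $T$ are $\lambda=\mathbb E\cos(\theta s)$, where $\theta=2\pi l/(kQ)\in[-\pi,\pi]\setminus\{0\}$ and $l$ is an integer. Both $Q+1$ and $Q+2$ are possible values of $s$, so $\lambda<1$.

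Let $\Phi_i=2^{-i}\sum_{r=1}^{2^i}e^{\mathrm i\theta r}$. Then
$$|\Phi_i-1|\le2^i|\theta|,\qquad|\Phi_i|\le\frac1{2^i|\sin(\theta/2)|}\le\frac\pi{2^i|\theta|}.$$
Use the first bound when $2^i|\theta|\le2$ and the second otherwise. The two geometric series sum to at most $4+\pi<8$. So $\mathbb E\,e^{\pm\mathrm i\theta r}$ is within $8/m$ of some real $y\in[0,1]$, namely the fraction of scales of the first kind.

It follows that $\lambda$ is within $8/m$ of
$$y\cdot\frac1{k-1}\sum_{j=1}^{k-1}e^{2\pi\mathrm ijl/k}.$$
This equals $y$ if $k$ divides $l$, and $-\rho y$ otherwise. ∎

*Proof of Claim 4.3.* Let $\Gamma_\rho$ be as in Theorem C.2. We first show that $\Gamma_\rho(\nu)\ge c_1\Psi(\nu)$ for some $c_1=c_1(k)\in(0,1]$.

Let $\nu$ be the Gaussian measure of $[t,\infty)$, and suppose that $t\ge1$. On the square $[t,t+1/t]^2$ the joint density is $\Omega(e^{-t^2/(1-\rho)})=\Omega(e^{-pt^2/2})$. Since $\nu=\Theta(e^{-t^2/2}/t)$ and $\ln(e/\nu)=\Theta(t^2)$,
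$$\Gamma_\rho(\nu)=\Omega\big(t^{-2}(\nu t)^p\big)=\Omega(\nu^pt^{2q})=\Omega(\Psi(\nu)).$$
For $t<1$, the value $\Gamma_\rho(\nu)$ is at least a positive constant, while $\Psi\le1$.

Now let $\nu(s)=\Pr[G(W)>s]$ and $h=\mathbb E\,\varphi(G(W))$. We may assume that $h>0$. Put $a=1-\rho/2$ and $h'=(\rho/2)^2h$. Since $\varphi'(s)=\ln(1/s)$,
$$\int_0^1\nu(s)\ln(1/s)\,ds=h=\int_0^1h's^{-a}\ln(1/s)\,ds.$$
So there is $s\in(0,1)$ such that $\nu':=h's^{-a}$ satisfies $\nu'\le\nu(s)\le1$. Theorem C.2, applied to the set $\{G>s\}$, gives
$$\mathbb E\,G(W)G(W')\ge s^2\,\Gamma_{\rho'}(\nu(s))\ge c_1s^2\Psi(\nu')-(\rho'-\rho).$$

We have $ap-2=q$. Also, since $\ln(e/\nu')\ge1$,
$$\ln(e/h')=\ln(e/\nu')+a\ln(1/s)\le\ln(e/\nu')\,(1+\ln(1/s))\le s^{-1}\ln(e/\nu').$$
Therefore
$$s^2\Psi(\nu')=(h')^p\big(s^{-1}\ln(e/\nu')\big)^q\ge\Psi(h')\ge(\rho/2)^{2p}\,\Psi(h).$$
The claim holds with $c=c_1(\rho/2)^{2p}$. ∎

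*Proof of Claim 5.2.* Off the diagonal, the edge probabilities are the entries of $A=d\,H\otimes J$. Every vertex has expected degree at most $d$, so its degree exceeds $\Delta$ with probability at most $0.01$.

The expected number of vertices on cycles of length $j$ is at most $\operatorname{tr}(A^j)\le d^j|X|$. Summing over $j\le g$ gives at most $g\sqrt b\,|X|=o(n)$. So the expected number of deleted vertices is at most $(0.01+o(1))n$, and Markov's inequality finishes the proof. ∎

*Proof of Claim 5.3.* Let $A=d\,H\otimes J$ and $A_\psi=d\,H_\psi\otimes J$, so that $\|A\|=d$ and $\|A_\psi\|\le d\eta$. The edges of a path are distinct and hence present independently. The expected number of chains is therefore at most
$$\mathbf 1^{\mathsf T}A_\psi\Big(\sum_{j=0}^LA^jA_\psi\Big)^{s-1}\mathbf 1\le n\big((L+1)d^{L+1}\eta\big)^s=n\,d^{-8(L+1)s}.$$
We have $n\le b^2$ and $(L+1)s\ge\log_d\sqrt b-(L+1)$. So the expectation is at most $d^{8(L+1)}b^{-2}$, which is at most $0.01$ for large $b_0$. ∎

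## C Probability Theorems

**Theorem C.1 (Invariance principle [MOO10]).** Fix a finite set $\Omega$ with the uniform measure, numbers $\kappa\in(0,1)$ and $\varepsilon>0$, and a uniformly continuous $\zeta:\mathbb R\to\mathbb R$. There are $\tau>0$ and $K$ such that, for every $R$ and every $g:\Omega^R\to[0,1]$ with $\max_a\mathrm{Inf}_a^{\le K}(g)\le\tau$,
$$|\mathbb E\,\zeta(\tilde g)-\mathbb E\,\zeta(g^*)|\le\varepsilon.$$
Here $\tilde g$ and $g^*$ are defined as in the proof of Claim 4.4.

This form follows from the version in [MOO10] for polynomials of bounded degree and test functions with bounded third derivative. Approximate $\zeta$ uniformly by a smooth function with bounded derivatives. Then discard the terms of degree above $K$, which have $L^2$ norm at most $\kappa^K$ on both sides.

**Theorem C.2 (Borell [Bor85]).** For $\rho\in[0,1)$, let $\Gamma_\rho(\nu)=\Pr[Z\ge t,\ Z'\ge t]$, where $Z,Z'$ are standard Gaussians of correlation $-\rho$ and $\Pr[Z\ge t]=\nu$. Let $W,W'$ be standard Gaussian vectors whose coordinate pairs are independent and have correlation $-\rho$. Then every set $B$ of Gaussian measure $\nu$ satisfies
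$$\Pr[W\in B,\ W'\in B]\ge\Gamma_\rho(\nu).$$
Moreover, $\Gamma_{\rho'}(\nu)\ge\Gamma_\rho(\nu)-(\rho'-\rho)$ for $0\le\rho\le\rho'\le0.6$.

The first statement is Borell's two-set inequality applied to $B$ and the complement of $-B$. The second holds because the derivative of $\Pr[Z\ge t,\ Z'\ge t]$ with respect to the correlation is the joint density at $(t,t)$, which is less than $1$ in this range.
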